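\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\nnz}{nnz}
\newcommand{\eps}{\varepsilon}
\newcommand{\bbF}{\mathbb F}
\newcommand{\sfT}{\mathsf T}
\newcommand{\ent}{\mathrm h}

\title{Disjointness and Kronecker Powers in Depth $d$\\ with $N^{1+O(1/d^2)}$ Wires}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how the size of a linear circuit for a Kronecker power depends on its depth. Alman and Li computed the $N\times N$ disjointness matrix in even depth $d$ with $O(N^{1+0.4989/d})$ wires, and a recent depth-2 circuit of Ye lowers the constant to $0.3978$. Both bounds come from stacking circuits of depth two, a method that can only give a term of order $1/d$ in the exponent. We replace $1/d$ by $1/d^2$. Our results are as follows.
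\begin{itemize}
\item Over every field, the disjointness matrix has depth-$d$ circuits of size $N^{1+O(1/d^2)}$ with coefficients $\pm1$. The order $1/d^2$ is optimal for bounded coefficients. It is also optimal for arbitrary coefficients, if the hypothesis behind a recent lower bound of Tomar holds.
\item The same size bound holds for the Walsh--Hadamard transform, and for every Kronecker product of square matrices of a fixed order.
\item At every even depth $d\ge4$, disjointness has circuits of size $O(N^{1+0.383/d})$. At depth two, the Walsh--Hadamard transform has circuits of size $O(N^{1.4151})$, improving $O(N^{1.443})$.
\end{itemize}
The main tool is a decomposition of the disjointness matrix, built from random subspaces, into a sparse matrix and a low-rank matrix whose factors are again disjointness matrices up to sparse corrections. We do not improve Ye's exponent for disjointness at depth two.
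\end{abstract}

\section{Introduction}

A \emph{linear circuit of depth $d$} for a matrix $M$ is a factorization $M=A_1A_2\cdots A_d$. Its \emph{size}, or number of wires, is $\sum_j\nnz(A_j)$, where $\nnz$ counts nonzero entries. We consider circuits for Kronecker powers, and mainly for the disjointness matrix $R_n=R_1^{\otimes n}$ and the Walsh--Hadamard matrix $H_n=H_1^{\otimes n}$, where
\[
R_1=\begin{bmatrix}1&1\\1&0\end{bmatrix},\qquad H_1=\begin{bmatrix}1&1\\1&-1\end{bmatrix}.
\]
Both have side length $N=2^n$. Throughout, $d$ is fixed and $n$ grows. Constant factors in size bounds may depend on $d$, while constants in exponents do not.

\subsection{Constructions and Recent Improvements}

Yates' algorithm~\cite{Yat37} divides the $n$ coordinates into $d$ groups and transforms one group per layer. This gives size $O(N^{1+1/d})$ for $H_n$ and $O(N^{1+0.585/d})$ for $R_n$. Later work has concentrated on depth two, and has reached larger depths by stacking: a depth-2 circuit of size $O(N^{1+c})$, applied in turn to $d/2$ groups of coordinates, gives a depth-$d$ circuit of size $O(N^{1+2c/d})$~\cite{Alm21,AGP23}.

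For $R_n$, the depth-2 exponent was lowered in a sequence of papers~\cite{JS13,AGP23,Ser22}. Alman and Li then proved the following theorem, which is our starting point.

\begin{theorem}[{\cite[Theorem 1.1]{AL25}}]\label{thm:AL}
For every field and every even $d$, the matrix $R_n$ has depth-$d$ circuits of size $O(N^{1+0.498848/d})$.
\end{theorem}

Ye has since improved the case $d=2$ twice~\cite{Ye26a,Ye26b}, most recently to the exponent $1.198863\ldots$. Table~\ref{tab} shows what stacking gives from each of these results. For $H_n$, the best depth-2 exponent we know of is $1.443$~\cite{AGP23}.

\begin{table}[ht]
\centering
\begin{tabular}{|l|l|l|}
\hline
Exponent & Depths & Reference\\\hline
$1+0.585/d$ & all & \cite{Yat37}\\
$1+0.544/d$ & even & \cite{JS13} and stacking\\
$1+0.4989/d$ & even & \cite{AL25}\\
$1+0.4897/d$ & even & \cite{Ye26a}\\
$1+0.3978/d$ & even & \cite{Ye26b} and stacking\\\hline
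$1+0.383/d$ & even, $d\ge4$ & Theorem~\ref{intro:small}\\
$1+O(1/d^2)$ & all & Theorem~\ref{intro:main}\\\hline
\end{tabular}
\caption{Exponents $\gamma$ for which $R_n$ has depth-$d$ circuits of size $O(N^\gamma)$ over every field.}
\label{tab}
\end{table}

The known lower bounds decay faster. Put
\[
E_d=\frac{1+\sqrt{(d-1)^2+1}}{d}=1+\frac1{2d^2}+O(d^{-3}).
\]
Tomar~\cite[Theorems B and C]{Tom26} shows that depth-$d$ circuits need $N^{E_{2d}-o(1)}$ wires for $R_n$ over every field, and $N^{E_d-o(1)}$ wires for $H_n$ in characteristic other than two. (The bound for $H_n$ is attributed there to an earlier note.) These results assume ``Hypothesis F,'' a case of a theorem in the OpenAI preprint \emph{Euclidean geometry in the asymptotic spectrum of tensors}. This leaves a gap between $1/d^2$ and $1/d$; see~\cite[Table 1]{Tom26}.

In unbounded depth, $N(\log N)^{1/2+o(1)}$ gates are now known to suffice, by another OpenAI preprint and~\cite[Theorem E]{Tom26}. We know that construction only through the account in~\cite{Tom26}, whose table lists no upper bound at fixed depth derived from it. We do not use it.

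\subsection{Circuits for Disjointness}

Our main result closes the gap up to the constant in the exponent.

\begin{theorem}[see Theorem~\ref{thm:main}]\label{intro:main}
There is an absolute constant $C$ such that, for every $d\ge1$, the matrix $R_n$ has depth-$d$ circuits of size $O(N^{1+C/d^2})$ with all coefficients in $\{0,1,-1\}$. The circuits are valid over every field.
\end{theorem}

A standard singular value argument shows that circuits over $\mathbb C$ with coefficients of modulus at most $1$ need $N^{1+0.64/d^2}$ wires (Proposition~\ref{prop:lower}). So in this model the exponent of $R_n$ is $1+\Theta(1/d^2)$, unconditionally. Under Hypothesis F the same is true for arbitrary coefficients over any field. None of our upper bounds depends on that hypothesis.

\subsection{Application: Circuits for Other Matrices}

Known reductions carry the bound from $R_n$ to other matrices. Part (b) below improves~\cite[Corollary 5.3]{AL25} for large $d$.

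\begin{corollary}[proved in Section~\ref{sec:other}]\label{intro:other}
Let $\bbF$ be any field.
\begin{enumerate}
\item[(a)] For each $q\ge2$ there is a constant $C_q$ such that every Kronecker product of $n$ matrices in $\bbF^{q\times q}$ has depth-$d$ circuits of size $O(N^{1+C_q/d^2})$, where $N=q^n$.
\item[(b)] For every $f\colon\{0,1\}^n\to\bbF$, the matrix $M_f[x,y]=f(x\vee y)$ has depth-$d$ circuits of size $N^{1+O(1/d^2)}$.
\end{enumerate}
\end{corollary}

In particular $H_n$ has depth-$d$ circuits of size $N^{1+O(1/d^2)}$, which again matches the conditional lower bound. These circuits must use large coefficients, because bounded coefficients require $\Omega(N^{1+1/d})$ wires for $H_n$~\cite{Pud00}.

\subsection{Small Depths}

The constant in Theorem~\ref{intro:main} is large; our proof gives $C=140000$. A simpler construction, which uses no cancellation, already beats stacking at depth four.

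\begin{theorem}[proved in Section~\ref{sec:small}]\label{intro:small}
The matrix $R_n$ has depth-$d$ circuits with coefficients in $\{0,1\}$ of size $O(N^{1+0.383/d})$ for every even $d\ge4$, and of size $N^{1+O(\log^2d/d^2)}$ for every $d\ge2$.
\end{theorem}

At depth two we do not improve Ye's bound for $R_n$. We do improve the bound for $H_n$.

\begin{theorem}[see Theorem~\ref{thm:had}]\label{intro:had}
The matrix $H_n$ has depth-2 circuits of size $O(N^{1.4151})$.
\end{theorem}

\section{Technical Overview}

\paragraph{Narrow Layers}
While a stacked circuit works on one group of coordinates, it carries all the other coordinates along unchanged. Its cost is therefore the cost of that group times the dimension of the idle part. If the idle part can be compressed by a factor $2^\lambda$, then the active part may use $2^\lambda$ times more wires for free. Both of our constructions for $d>2$ exploit this.

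\paragraph{Sparse Plus Low Rank}
Since $R_m$ is invertible, we cannot compress all of it. Instead we write it as a sparse matrix plus a matrix of rank $2^{m-\lambda}$, and expand a Kronecker power of this sum. Using rigidity upper bounds in this way to build circuits goes back to~\cite{Alm21,AGP23}. The usual decompositions~\cite{AW17,Alm21,Kiv21} keep a window of Hamming weights, and they lead to about $2^{\sqrt{\lambda m}\log(m/\lambda)}$ entries per row in the sparse part. We need to remove the logarithm. We also need to be able to compute the factors of the low-rank part.

\paragraph{Random Subspaces}
Up to signs and permutations, $R_m$ is conjugate to the translation $x\mapsto x+(1,\dots,1)$ of $\bbF_2^m$, and the conjugating matrix is $R_m$ itself. A translation along only $k$ coordinates corresponds to a matrix with at most $2^k$ entries per row. The sum of all translations in a coset of an $r$-dimensional subspace has rank $2^{m-r}$. Hence, modulo low rank, a translation equals minus the sum of the other $2^r-1$ translations in its coset. If the subspace is random, these involve only about half as many coordinates. This step is similar in spirit to the probabilistic polynomials of Razborov~\cite{Raz87} and Smolensky~\cite{Smo87}.

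We then repeat the step on every new term, doubling $r$ in each round to pay for the number of terms. After $k$ rounds there are $2^{O(2^k\lambda)}$ terms, on about $m/2^k$ coordinates each. Taking $2^k\approx\sqrt{m/\lambda}$ gives $2^{O(\sqrt{\lambda m})}$ entries per row.

\paragraph{The Recursion}
Let $D(\eps)$ be the depth needed for size $N^{1+\eps}$, and take $\lambda=A\eps m$ for a constant $A$. The sparse factors can be spread over $O(\sqrt{A/\eps})$ layers. To pass through the low-rank factors we must apply disjointness matrices, which looks circular. However, each block we compress enlarges the budget for the remaining blocks. This lets us treat $O(\log A)$ groups of doubling size, each by a circuit of depth $D(A\eps)$. We obtain
\[
D(\eps)\le O(\sqrt{A/\eps})+O(\log A)\cdot D(A\eps).
\]
Since $\log A$ grows more slowly than $\sqrt A$, a large constant $A$ gives $D(\eps)=O(1/\sqrt\eps)$.

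\subsection{Outline}
Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:decomp} proves the decomposition. Section~\ref{sec:main} proves Theorem~\ref{intro:main}, the lower bound for bounded coefficients, and Corollary~\ref{intro:other}. Sections~\ref{sec:small} and~\ref{sec:had} prove Theorems~\ref{intro:small} and~\ref{intro:had}.

\section{Preliminaries}\label{sec:prelim}

We identify subsets of $[m]=\{1,\dots,m\}$ with vectors in $\bbF_2^m$, so that $+$ is symmetric difference. The binary entropy function is denoted $\ent$.

For an integer matrix $A$, let $\|A\|$ be the sum of the absolute values of its entries. Then $\nnz(A)\le\|A\|$ and $\|A\otimes B\|=\|A\|\,\|B\|$. The \emph{weight} of an integer circuit $A_1\cdots A_d$ is $\sum_j\|A_j\|$. We use the following elementary facts.
\begin{enumerate}
\item Tensoring every layer of a circuit for $M$ with $I_w$ gives a circuit for $M\otimes I_w$ and multiplies the weight by $w$.
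\item Circuits of the same depth can be placed side by side to compute the sum or the direct sum of their matrices, with at most the total weight. Depth can be increased by inserting identity layers.
\item Permuting, negating or deleting rows and columns of $M$ does not increase the weight.
\item An integer circuit of depth $d$ and weight $W$ gives a circuit of depth $2d$ and size $2W$ with coefficients in $\{0,\pm1\}$. To see this, replace a wire with coefficient $c$ by $|c|$ paths of length two.
\end{enumerate}

Let $X=\left[\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right]$. A direct calculation gives
\[
R_1^{-1}=\begin{bmatrix}0&1\\1&-1\end{bmatrix},\qquad
T_1:=R_1XR_1^{-1}=\begin{bmatrix}1&0\\1&-1\end{bmatrix}.
\]
Both matrices equal $R_1$ up to permuting and negating rows and columns. Hence $R_n$, $R_n^{-1}$ and $T_n:=T_1^{\otimes n}$ have circuits of the same depths and weights. Also, $R_n$ is a submatrix of $R_{n'}$ for $n'\ge n$, so we may round $n$ up by $o(n)$ when convenient.

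\begin{definition}
For $\eps>0$, let $D(\eps)$ be the least $d$ such that the matrices $R_n$ have integer circuits of depth $d$ and weight at most $2^{(1+\eps)n+o(n)}$.
\end{definition}

Each layer of Yates' depth-$d$ circuit has weight at most $2^n(3/2)^{\lceil n/d\rceil}$. Therefore
\begin{equation}\label{eq:yates}
D(\eps)\le\lceil1/\eps\rceil.
\end{equation}

\section{A Decomposition from Random Subspaces}\label{sec:decomp}

\begin{lemma}\label{lem:decomp}
Let $m,\lambda$ be positive integers with $\lambda+2\le m$, and put $s=2\sqrt{(\lambda+2)m}$. There are an integer $w\le2^{m-\lambda}$ and integer matrices $S$, $B$, $B'$, of shapes $2^m\times2^m$, $2^m\times w$ and $w\times2^m$, such that
\[
T_m=S+R_m\,B\,B'\,R_m^{-1}
\qquad\text{and}\qquad
\|S\|,\ \|B\|,\ \|B'\|\le2^{m+s}.
\]
\end{lemma}

\begin{proof}
For $A\subseteq[m]$, let $X^A$ be the permutation matrix of $x\mapsto x+A$ on $\bbF_2^m$. It is the Kronecker product with $X$ in the positions of $A$ and $I_2$ elsewhere. So $R_mX^AR_m^{-1}$ has $T_1$ in the positions of $A$ and $I_2$ elsewhere, and
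\begin{equation}\label{eq:norm}
R_mX^{[m]}R_m^{-1}=T_m,\qquad \|R_mX^AR_m^{-1}\|=2^m(3/2)^{|A|}.
\end{equation}

For a subspace $V\subseteq\bbF_2^m$ of dimension $r$, let $B_V$ be the $2^m\times2^{m-r}$ incidence matrix between points and cosets of $V$. It has $\|B_V\|=2^m$. The matrices $B_VB_V^\sfT$ and $\sum_{y\in V}X^y$ are equal, since each has entry $1$ at $(x,x')$ if $x+x'\in V$ and entry $0$ otherwise. Multiplying by $X^A$ gives
\begin{equation}\label{eq:step}
X^A=X^AB_VB_V^\sfT-\sum_{y\in V,\ y\ne0}X^{A+y}.
\end{equation}

\emph{The process.} Choose the integer $k\ge0$ for which $\xi:=2^k\sqrt{(\lambda+2)/m}$ lies in $(1/2,1]$. Define
\[
r_j=2^{j-1}(\lambda+2)-1,\qquad \rho_j=r_1+\dots+r_j=(2^j-1)(\lambda+2)-j.
\]
Note that $r_j-\rho_{j-1}=\lambda+j$.

We maintain a list of signed subsets of $[m]$, with repetitions allowed. The initial list $\mathcal L_0$ has the single item $+[m]$. In round $j=1,\dots,k$, we form $\mathcal L_j$ by treating each item $\pm A$ of $\mathcal L_{j-1}$ as follows.
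\begin{itemize}
\item If $|A|<r_j$, keep the item.
\item Otherwise, choose a uniformly random $r_j$-dimensional subspace $V$ of the space of subsets of $A$. Set aside the matrix $\pm X^AB_VB_V^\sfT$, and replace the item by the $2^{r_j}-1$ items $\mp(A+y)$ for nonzero $y\in V$.
\end{itemize}
By~\eqref{eq:step}, $X^{[m]}$ equals the sum of the matrices set aside plus $\sum_{\pm A\in\mathcal L_k}\pm X^A$. Also $|\mathcal L_j|\le2^{\rho_j}$ for every $j$.

\emph{The low-rank part.} Let $B$ consist of the left factors $\pm X^AB_V$ of the matrices set aside, placed side by side. Let $B'$ consist of the right factors $B_V^\sfT$, stacked in the same order. Then $BB'$ is the sum of the matrices set aside, and its inner dimension is
\[
w\le\sum_{j=1}^k2^{\rho_{j-1}}\cdot2^{m-r_j}=\sum_{j=1}^k2^{m-\lambda-j}\le2^{m-\lambda}.
\]
At most $\sum_{j=1}^k2^{\rho_{j-1}}\le2^{\rho_k}$ matrices are set aside. Since $\rho_k\le\xi\sqrt{(\lambda+2)m}\le s$, we get $\|B\|,\|B'\|\le2^{m+s}$.

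\emph{The sparse part.} Let $S=\sum_{\pm A\in\mathcal L_k}\pm R_mX^AR_m^{-1}$. The identity in the lemma then follows from~\eqref{eq:norm}. Write $W_j(z)=\sum_{\pm A\in\mathcal L_j}z^{|A|}$, so that $\|S\|\le2^mW_k(3/2)$. We claim that, for $1\le z\le2$,
\begin{equation}\label{eq:potential}
\mathbb E\bigl[W_j(z)\mid\mathcal L_{j-1}\bigr]\le2^{r_j}\,W_{j-1}\Bigl(\frac{1+z}2\Bigr).
\end{equation}
An item that is kept contributes $z^{|A|}\le2^{r_j}\le2^{r_j}((1+z)/2)^{|A|}$. For an item that is replaced, each nonzero $y\subseteq A$ lies in $V$ with probability $(2^{r_j}-1)/(2^{|A|}-1)\le2^{r_j-|A|}$. Its expected contribution is therefore at most
\[
2^{r_j-|A|}\sum_{y\subseteq A}z^{|A|-|y|}=2^{r_j}\Bigl(\frac{1+z}2\Bigr)^{|A|}.
\]
This proves~\eqref{eq:potential}. Applying it $k$ times, starting from $z=3/2$, gives
\[
\mathbb E\,W_k(3/2)\le2^{\rho_k}(1+2^{-k-1})^m .
\]
The base-2 logarithm of the right side is at most
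\[
2^k(\lambda+2)+0.73\cdot2^{-k}m=(\xi+0.73/\xi)\sqrt{(\lambda+2)m}\le s,
\]
because $\xi+0.73/\xi\le1.96$ on $[1/2,1]$. So some outcome of the process has $\|S\|\le2^{m+s}$. The bounds on $w$, $B$ and $B'$ hold for every outcome.
\end{proof}

\section{Circuits of Size $N^{1+O(1/d^2)}$}\label{sec:main}

\subsection{The Recursion}

\begin{lemma}\label{lem:rec}
Let $0<\eps<1/1023$ and $\mu=1023\,\eps$. Then
\[
D(\eps)\le\Bigl\lceil\frac{2\sqrt\mu}{\eps}\Bigr\rceil+20\Bigl(D(\mu)+\Bigl\lceil\frac2{\sqrt\mu}\Bigr\rceil\Bigr).
\]
\end{lemma}

\begin{proof}
We may assume that $n=m^2$ with $m$ large. Divide the coordinates into $m$ blocks of $m$ coordinates each. Apply Lemma~\ref{lem:decomp} with $\lambda=\lceil\mu m\rceil$, so that
\[
w\le2^{m-\mu m},\qquad s\le2\sqrt\mu\,m+O(1).
\]
Here and below, implied constants may depend on $\eps$. Put $L=R_mBB'R_m^{-1}$. Then
\[
T_n=(S+L)^{\otimes m}=\sum_{J\subseteq[m]}M_J,
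\]
where $M_J$ is the Kronecker product with $L$ on the blocks in $J$ and $S$ on the other blocks. There are only $2^m=2^{o(n)}$ terms. It therefore suffices to compute each $M_J$ in the stated depth with weight $2^{(1+\eps)n+o(n)}$, uniformly in $J$. We do this in three phases. At all times the vector being transformed is indexed by a product of sets, one for each block, and each of these sets has size $2^m$ or $w$.

\emph{Phase 1: the sparse factors.} Let $u_0=\lceil2\sqrt\mu/\eps\rceil$. Divide the blocks outside $J$ into $u_0$ batches of at most $m/u_0+1$ blocks. Use one layer per batch, applying $S$ to its blocks and the identity to all others. Each layer has weight at most
\[
2^{n+s(m/u_0+1)}\le2^{(1+\eps)n+O(m)}.
\]

\emph{Phase 2: compressing.} For $i=1,\dots,10$ put $t_i=\lceil2^{i-1}m/1023\rceil$. These numbers sum to at least $m$. Divide $J$ into groups $J_1,\dots,J_{10}$ with $|J_i|\le t_i$, filling each group before starting the next. For $i=1,\dots,10$ in this order, apply $R_m^{-1}$ to every block of $J_i$, and then apply $B'$ to every block of $J_i$.

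Empty groups need only identity layers, so suppose that $J_i$ is nonempty. The earlier groups are then full, and each of their blocks already has dimension $w$. Hence, throughout the treatment of $J_i$, the total dimension is at most
\[
\Delta_i:=2^{n-\mu m(t_1+\dots+t_{i-1})}\le2^{n-(2^{i-1}-1)\eps n}.
\]
Since $\mu mt_i\le2^{i-1}\eps n+m$, it follows that
\begin{equation}\label{eq:budget}
\Delta_i\cdot2^{\mu mt_i}\le2^{(1+\eps)n+m}.
\end{equation}

The first step applies $R_{n_i}^{-1}\otimes I$, where $n_i=m|J_i|\le mt_i$. By the definition of $D(\mu)$, it can be done in depth $D(\mu)$ with weight at most $\Delta_i\,2^{\mu n_i+o(n)}$.

For the second step, divide $J_i$ into $u=\lceil2/\sqrt\mu\rceil$ batches of at most $t_i/u+1$ blocks, and use one layer per batch. Each layer has weight at most
\[
\Delta_i\,2^{s(t_i/u+1)}\le\Delta_i\,2^{\mu mt_i+O(m)}.
\]
By~\eqref{eq:budget}, both steps have weight at most $2^{(1+\eps)n+o(n)}$. The phase has depth $10(D(\mu)+u)$.

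\emph{Phase 3: expanding.} For $i=10,\dots,1$ in this order, apply $B$ to every block of $J_i$, in $u$ batches, and then apply $R_m$ to every block of $J_i$. While $J_i$ is being treated, the groups $J_1,\dots,J_{i-1}$ are still compressed. So the estimates of Phase 2 apply unchanged, and this phase also has depth $10(D(\mu)+u)$.

In total, each block of $J$ has been multiplied by $R_mBB'R_m^{-1}=L$, and every other block by $S$. The circuit thus computes $M_J$, in depth $u_0+20(D(\mu)+u)$.
\end{proof}

\begin{theorem}\label{thm:main}
For all $0<\eps\le1$ we have $D(\eps)\le180/\sqrt\eps$. Consequently, Theorem~\ref{intro:main} holds with $C=140000$.
\end{theorem}

\begin{proof}
We use induction on the least integer $j\ge1$ with $1023^j\eps\ge1$. If $\eps\ge1/1023$, then~\eqref{eq:yates} gives $D(\eps)\le2/\eps\le64/\sqrt\eps$. Otherwise let $\mu=1023\eps<1$. Lemma~\ref{lem:rec} and the induction hypothesis give
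\[
D(\eps)\le\frac{65}{\sqrt\eps}+20\cdot\frac{180+3}{\sqrt{1023\,\eps}}\le\frac{65+115}{\sqrt\eps}.
\]

Now let $d\ge360$ and $\eps=(180/\lfloor d/2\rfloor)^2$, so that $\eps<131000/d^2$. There is an integer circuit for $R_n$ of depth $\lfloor d/2\rfloor$ and weight $2^{(1+\eps)n+o(n)}$. Fact 4 of Section~\ref{sec:prelim} turns it into a circuit of depth at most $d$ and size $O(N^{1+C/d^2})$ with coefficients in $\{0,\pm1\}$. For $d<360$ we have $C/d^2>1$, and the trivial circuit suffices. All identities hold over $\mathbb Z$, and hence over every field.
\end{proof}

\subsection{Optimality for Bounded Coefficients}

The next bound follows the approach of Pudl\'ak~\cite{Pud00}, with a sum of powers of singular values in place of the determinant. For $d=2$ it gives the known bound $\sqrt5^{\,n}$; see~\cite{JS13} and~\cite[Corollary 10.10]{Ye26b}.

\begin{proposition}\label{prop:lower}
Let $d\ge2$. Every depth-$d$ circuit for $R_n$ over $\mathbb C$ whose coefficients have modulus at most $1$ has size at least $N^{1+0.64/d^2}$.
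\end{proposition}

\begin{proof}
Let $R_n=A_1\cdots A_d$. Write $\sigma_1\ge\sigma_2\ge\cdots$ for singular values, padded with zeros. Horn's inequality~\cite[Section 3.3]{HJ91} implies that $\sum_i\sigma_i(A_1\cdots A_d)^p\le\sum_i\prod_j\sigma_i(A_j)^p$ for all $p>0$. Taking $p=2/d$ and using the AM--GM inequality, we get
\[
\sum_i\sigma_i(R_n)^{2/d}\le\frac1d\sum_{j}\sum_i\sigma_i(A_j)^2\le\frac1d\sum_j\nnz(A_j).
\]
The singular values of $R_1$ are $\varphi=(1+\sqrt5)/2$ and $1/\varphi$. So the left side equals $N(\cosh x)^n$, where $x=2\ln\varphi/d<0.482$. Finally,
\[
\log_2\cosh x\ge\frac{x^2/2-x^4/12}{\ln2}\ge\frac{0.48\,x^2}{\ln2}\ge\frac{0.64}{d^2}.\qedhere
\]
\end{proof}

\subsection{Other Matrices}\label{sec:other}

The reductions below are known~\cite{Alm21,AL25}; we include them for completeness.

\begin{proof}[Proof of Corollary~\ref{intro:other}]
(a) An elementary row operation equals $R_1\oplus I_{q-2}$ up to permuting and scaling rows and columns. By Gaussian elimination, there is therefore a number $g=g(q)$ such that every $q\times q$ matrix can be written as $P_0G_1P_1\cdots G_gP_g$. Here each $G_j$ is $I_q$ or $R_1\oplus I_{q-2}$, and each $P_j$ has at most one nonzero entry in every row and column.

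A Kronecker product of $n$ such matrices factors in the same pattern. A Kronecker product of $P$'s can be merged into an adjacent layer at no cost. A Kronecker product of $G$'s is, after permuting rows and columns, a direct sum of matrices $R_j$ with $0\le j\le n$, of total order $N$. By Theorem~\ref{intro:main}, it has a circuit of depth $d'=\lfloor d/g\rfloor$ and size $O(N\cdot2^{Cn/d'^2})$. Composing $g$ such circuits proves the claim for $d\ge g$. For $d<g$ the claim is trivial once $C_q\ge g^2$.

(b) M\"obius inversion gives a function $\hat f$ with $f(x)=\sum_{z\supseteq x}\hat f(z)$. Hence $M_f=Z\Lambda Z^\sfT$, where $\Lambda$ is diagonal with entries $\hat f(z)$, and $Z[x,z]$ is the indicator of $x\subseteq z$. The matrix $Z$ is $R_n$ with its columns permuted. For $d\ge2$, use Theorem~\ref{intro:main} twice with depth $\lfloor d/2\rfloor$. The case $d=1$ is trivial.
\end{proof}

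\section{Circuits without Cancellation}\label{sec:small}

In this section the compression comes from fixing Hamming weights. Restricting to fixed weights is a standard step at depth two~\cite{AL25,Ye26b}. Here we use it to shrink the idle blocks. We need one external result.

\begin{theorem}[{\cite[Theorem 7.7]{Ye26b}}]\label{thm:ye}
The matrix $R_m$ has depth-2 circuits of size $O(2^{1.1989m})$ with coefficients in $\{0,1\}$, valid over $\mathbb Z$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{intro:small}]
Assume $n=m^4$, and divide the coordinates into $m^3$ blocks of size $m$. For each block $i$, fix the weight $p_im$ of the row index and the weight $q_im$ of the column index. Let $M_i$ be the resulting submatrix of $R_m$. This splits $R_n$ into $(m+1)^{2m^3}=2^{o(n)}$ disjoint submatrices $\bigotimes_iM_i$, and it suffices to treat one of them. We may assume that $\kappa_i:=1-p_i-q_i\ge0$ for all $i$, since otherwise the submatrix is zero.

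Let $a$, $b$ and $\kappa$ be the averages over $i$ of $1-\ent(p_i)$, $1-\ent(q_i)$ and $\kappa_i$. Transposing if necessary, assume $a\le b$. Pinsker's inequality gives $1-\ent(p)\ge2(p-\frac12)^2/\ln2$, so by convexity
\begin{equation}\label{eq:pinsker}
a+b\ge\kappa^2/\ln2.
\end{equation}

\emph{A schedule.} Suppose that the $M_i$ have circuits of a common depth $e\in\{1,2\}$ and of size $O(2^{(1+c_i)m})$. Suppose also that $c_i$ is a bounded function of $(p_i,q_i)$ whose average is at most some $c>0$. We use two choices.
\begin{itemize}
\item With $e=1$ we can take $c_i=\ent(\kappa_i)-\kappa_i$, because $\nnz(M_i)\le\binom m{\kappa_im}2^{(1-\kappa_i)m}$. By concavity, the average is at most $\ent(\kappa)-\kappa$.
\item With $e=2$ we can take $c_i=c=0.1989$, by Theorem~\ref{thm:ye}.
\end{itemize}

Let $\theta_1,\dots,\theta_k\ge0$ sum to $1$. Distribute the blocks among $k$ stages so that, for every value of $(p_i,q_i)$, stage $j$ receives a $\theta_j$ fraction of the blocks with that value, up to one block. The rounding affects only $O(m^3)=o(n)$ coordinates.

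Now $\bigotimes_iM_i=F_1\cdots F_k$, where $F_j$ is the following Kronecker product. On a block $i$ of stage $j$ it is $M_i$. On a block of an earlier stage it is the identity on the columns of $M_i$, which number at most $2^{\ent(q_i)m}$. On a block of a later stage it is the identity on the rows of $M_i$, which number at most $2^{\ent(p_i)m}$. Taking Kronecker products layer by layer, $F_j$ has a depth-$e$ circuit of size at most $2^{(1+\eps_j)n+o(n)}$, where
\[
\eps_j=c\,\theta_j-b\sum_{l<j}\theta_l-a\sum_{l>j}\theta_l .
\]
This bound remains valid if $a$ and $b$ are decreased. Equal fractions give $\eps_j\le c/k$. Alternatively, take $\theta_j$ proportional to $\gamma^{j-1}$, where $\gamma=(c+b)/(c+a)$. Then $\eps_{j+1}-\eps_j=(c+a)\theta_{j+1}-(c+b)\theta_j=0$, so every $\eps_j$ equals
\begin{equation}\label{eq:sched}
\eps=\frac{c+a}{1+\gamma+\dots+\gamma^{k-1}}-a.
\end{equation}

\emph{The first bound.} If $\kappa\le0.105$, then $\ent(\kappa)-\kappa<0.38$. We use $d$ equal stages of depth one and get $\eps_j\le0.38/d$.

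If $\kappa>0.105$, then~\eqref{eq:pinsker} gives $a+b\ge\eta:=0.0159$. Scale $a$ and $b$ down so that $a+b=\eta$. Use $k=d/2\ge2$ stages of depth two, with $c=0.1989$. Since $\gamma\ge1$, the AM--GM inequality shows that the denominator in~\eqref{eq:sched} is at least $k\sqrt\gamma$. Hence
\[
k\eps\le(c+a)^{3/2}(c+\eta-a)^{-1/2}-2a .
\]
The right side is convex in $a\in[0,\eta/2]$. At the two endpoints it equals $0.19139\ldots$ and $0.19095$. So $\eps\le0.3828/d$. In both cases the exponent is strictly less than $1+0.383/d$, which absorbs the $o(n)$ terms.

\emph{The second bound.} Use $k=d$ stages of depth one. If $\kappa\le1/d$, equal fractions give $\eps_j\le\ent(1/d)/d=O(\log d/d^2)$. Otherwise take $c=\kappa\log_2(4/\kappa)\ge\ent(\kappa)$ and replace $a$ by $0$. By~\eqref{eq:pinsker} we have $b\ge\kappa^2/2$. The denominator in~\eqref{eq:sched} is at least $\binom d2(\gamma-1)=\binom d2\,b/c$, so
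\[
\eps\le\frac{c^2}{\binom d2\,b}\le\frac{2\log_2^2(4d)}{\binom d2}.\qedhere
\]
\end{proof}

\section{The Walsh--Hadamard Transform in Depth Two}\label{sec:had}

We move every index close to the origin using a covering code, and then expand in monomials. Coverings were used for related matrices by Fredman and Volper~\cite{FV82}. They are combined with signed monomials, for the partial match matrix, in~\cite[Section 12]{Ye26b}.

\begin{theorem}\label{thm:had}
The matrix $H_n$ has an integer circuit of depth two in which every input and every output meets $O(n^2(4/3)^n)$ wires. In particular, its size is $O(N^{1.4151})$.
\end{theorem}

\begin{proof}
Since $H_n$ is a submatrix of $H_{n+1}$, we may assume that $3$ divides $n$. Choose $\lceil n2^n/\binom n{n/3}\rceil$ points of $\bbF_2^n$ independently at random. A fixed point is at distance more than $n/3$ from all of them with probability at most $e^{-n}$. So there is a set $\mathcal C$ of size $O(n^22^{(1-\ent(1/3))n})$ such that every $x$ can be written as $x=c(x)+x'$, with $c(x)\in\mathcal C$ and $|x'|\le n/3$.

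Over $\bbF_2$ we have $\langle x,y\rangle=\langle x,c(y)\rangle+\langle c(x),y'\rangle+\langle x',y'\rangle$. Therefore
\[
H_n[x,y]=(-1)^{\langle x,c(y)\rangle}\,(-1)^{\langle c(x),y'\rangle}\sum_{W\subseteq x'\cap y'}(-2)^{|W|}.
\]
Create a middle gate for each triple $(c_1,c_2,W)$ with $c_1,c_2\in\mathcal C$ and $W\subseteq[n]$. Join it to the output $x$ if $c(x)=c_1$ and $W\subseteq x'$, with coefficient $(-1)^{\langle x,c_2\rangle}(-2)^{|W|}$. Join it to the input $y$ if $c(y)=c_2$ and $W\subseteq y'$, with coefficient $(-1)^{\langle c_1,y'\rangle}$. By the displayed identity, this circuit computes $H_n$.

Each input and output meets at most $|\mathcal C|\,2^{n/3}$ wires. The claim follows because $1-\ent(1/3)+1/3=\log_2(4/3)<0.41504$.
\end{proof}

By~\cite[Theorem 7.2]{AL25}, the degree bound also gives an algorithm. Among $t$ vectors in $\bbF_2^n$, the pairs that are orthogonal modulo $2$ can be counted in time $\tilde O(t\cdot1.334^n)$. The bound in~\cite{AL25} is $\tilde O(t\cdot1.36^n)$.

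\section{Discussion}

Three questions remain open. First, at depth two the exponent of $R_n$ with bounded coefficients lies between $\log_2\sqrt5=1.1609\ldots$ and Ye's $1.1988\ldots$, and our methods did not narrow this range. Second, we have determined the order $1/d^2$ but not its constant, and the constants in Theorem~\ref{thm:main} and Proposition~\ref{prop:lower} are far apart. Third, we do not know whether the factor $\log^2d$ in Theorem~\ref{intro:small} can be removed without using cancellation.

\end{document}
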